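# The slope of $\overline{\mathcal M}_g$ is asymptotic to $48\pi^2/(\log g)^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bakker and Grushevsky recently proved that the slope $s_g$ of the effective cone of $\overline{\mathcal M}_g$ has order of magnitude $(\log g)^{-2}$. We prove that $(\log g)^2s_g\to48\pi^2$. For the upper bound we use Moriwaki's modification of the canonical kernel bundle along reducible fibres to show that separating nodes cost asymptotically nothing. For the lower bound we show that an effective divisor of small slope forces the existence of very many hyperbolic surfaces of large systole, and that the number of such surfaces has a sharp threshold at systole $\log g$.

## 1. Introduction

We work over $\mathbb C$, with divisor classes on the moduli stack. Let $\lambda$ be the Hodge class and $\delta=\sum\delta_i$ the boundary class of $\overline{\mathcal M}_g$. The slope of $\overline{\mathcal M}_g$ is
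$$s_g=\inf\{s\in\mathbb Q:\ s\lambda-\delta\text{ is }\mathbb Q\text{-effective}\}.$$

### Previous results

Harris and Morrison [HM] conjectured that $s_g\ge 6+12/(g+1)$. Farkas and Popa [FP] disproved this. Pandharipande [P] proved that $s_g\ge 60/(g+4)$. Chen, Farkas and Morrison [CFM] survey the problem of finding the behaviour of $s_g$ in large genus. The best known result is the theorem of Bakker and Grushevsky [BG]: there are constants $0<c<C$ with
$$\frac{c}{(\log g)^2}\le s_g\le\frac{C}{(\log g)^2}.$$
Their argument, which is not optimized, gives $C=1536\pi^2$ for large $g$. The theorem leaves open whether $(\log g)^2s_g$ converges, and to what value.

### New results

Put $\kappa=12\lambda-\delta$ and
$$\tau_g=\sup\{t:\ \kappa-t\delta\text{ is pseudo-effective}\},\qquad\text{so that}\qquad s_g=\frac{12}{1+\tau_g}.$$

**Theorem A.** *For all sufficiently large $g$,*
$$\log g-8\log\log g\ \le\ 2\pi\sqrt{\tau_g}\ \le\ \log g+22(\log g)^{2/3}.$$
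*In particular,*
$$s_g=\frac{48\pi^2}{(\log g)^2}\Big(1+O\big((\log g)^{-1/3}\big)\Big).$$

This gives the asymptotically sharp slope inequality for fibrations whose fibres have general moduli.

**Corollary.** *Let $\varepsilon>0$ and let $g$ be large. There is a proper closed subset $Z\subset\overline{\mathcal M}_g$ such that every family of stable curves over a smooth projective curve $B$ not mapping into $Z$ satisfies*
$$\deg_B\delta\le\frac{48\pi^2+\varepsilon}{(\log g)^2}\,\deg_B\lambda .$$
*No such $Z$ exists if $48\pi^2+\varepsilon$ is replaced by $48\pi^2-\varepsilon$.*

The lower bound for $s_g$ rests on a counting theorem. Let $\mathcal N_g(L)$ be the least size of a set of closed Riemann surfaces of genus $g$ with the following property: every closed hyperbolic surface of genus $g$ and systole at least $L$ is $2$-quasiconformally homeomorphic to a member of the set. The thick part of moduli space has covering number $g^{2g}e^{O(g)}$ by [FKM]. Relative to this size, there is a sharp threshold at $L\sim\log g$.

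**Theorem B.** *For all sufficiently large $g$:*

1. $\mathcal N_g\big(\log g+21(\log g)^{2/3}\big)\le g^{2g}\exp\big(-\tfrac12 g(\log g)^{1/6}\big)$;
2. $\mathcal N_g\big(\log g-8\log\log g\big)\ge g^{2g}\exp\big(-O(g\log\log g)\big)$.

### Method and credits

Moriwaki [Mo1] applied Bogomolov's inequality to the kernel of $f^*f_*\omega_f\to\omega_f$. His key observation is that semistability is needed only on the generic fibre, so the bundle may be changed by elementary transformations along reducible fibres. This raises the coefficient of $\delta_i$ in the resulting inequality from $3g-2$ to $4i(g-i)$, at no cost in $\lambda$.

We use this gain in §5.2 to show that a divisor with a large coefficient of $\delta_0$ yields one with essentially the same coefficient on the whole boundary. Adding two classes of comparable size, one for $\delta_0$ and one for the other $\delta_i$, as in [BG], loses a constant factor. For $\delta_0$ itself we use the iterated boundary restriction of [BG], with about $g/(\log g)^4$ steps.

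The use of plumbing discs for lower bounds is also due to [BG]. In §3 we prove a version with the sharp constant, using the Weil–Petersson metric in place of the Hodge metric. Combining it with an upper bound for all systoles cannot give Theorem A, because some surfaces have systole at least $\frac43\log g-O(1)$ [BS]. There are two further steps.

- A Poincaré–Siegel argument [Si] shows that a divisor of small slope forces *many* surfaces of large systole (§3).
- Theorem B(1) shows that there are not so many (§4). Its proof combines counting by triangulations, as in [FKM], a second moment argument modelled on percolation on trees [Ly], and the Kleitman–Winston method.

Throughout, $\Lambda=\log g$ and implied constants are absolute.

## 2. Quoted results

On $\overline{\mathcal M}_{g,n}$ put $\psi=\sum\psi_i$ and $\kappa=12\lambda-\delta+\psi$.

**(F1)** [ACG] The class $\kappa$ is ample, and each $\psi_i$ is nef and big. The class $\kappa$ pulls back to $\kappa$ under gluing maps. We also use the standard formulas for pulling back $\psi$ classes and boundary classes under gluing and forgetful maps.

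**(F2)** (Wolpert [W1, W2, W3]; for continuity see also [SSW].) The line bundle $\kappa$ on $\overline{\mathcal M}_g$ has a continuous Hermitian metric whose first Chern form on $\mathcal M_g$ is $\omega_{WP}/2\pi^2$. On a holomorphic family of smooth curves with parameter $z=x+iy$, this form is
$$\frac1{\pi^2}\Big(\int_{X_z}|\mu_0|^2\,dA\Big)\,dx\wedge dy .$$
Here $\mu_0$ is the harmonic Beltrami differential representing $\partial/\partial z$, and $dA$ is the area form of curvature $-1$.

The harmonic representative minimizes the $L^2$ norm. So for a holomorphic section $F$ of $k\kappa$, and any Beltrami differential $\mu$ representing $\partial/\partial z$, the Poincaré–Lelong formula gives
$$(\partial_x^2+\partial_y^2)\log\|F\|\ \ge\ -\frac{2k}{\pi}\int_{X_z}|\mu|^2\,dA. \tag{2.1}$$

**(F3)** (Mirzakhani [Mi, Lemma 3.2 and Theorem 3.5].) With $d=3g-3+n$, put
$$V_{g,n}(L_1,\dots,L_n)=\frac1{d!}\Big(2\pi^2\kappa+\tfrac12\sum L_i^2\psi_i\Big)^d .$$
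Write $V_{g,n}=V_{g,n}(0,\dots,0)$ and $V_g=V_{g,0}$. Then
$$V_{g,n}(L_1,\dots,L_n)\le e^{\sum L_i/2}V_{g,n},\qquad V_{g-1,n+4}\le V_{g,n+2},$$
$$V_{g-1,2}/V_g\to1,\qquad V_g=g^{2g}e^{O(g)}.$$

**(F4)** (Pandharipande [P].) For $g\ge2$ we have $s_g\ge60/(g+4)$. Equivalently, $\tau_g\le (g-1)/5$.

**(F5)** (Moriwaki [Mo1, Mo2].) The class
$$(8g+4)\lambda-g\delta_0-\sum_{i=1}^{\lfloor g/2\rfloor}4i(g-i)\delta_i$$
is pseudo-effective. It is computed in [Mo1] as the discriminant of the modified kernel bundle, and its weak positivity is proved in [Mo2].

**(F6)** (Kleitman–Winston; see [Sa, Lemma 1].) Let $\Gamma$ be a graph on $N$ vertices. Let $q$ be a positive integer, let $\beta\in[0,1]$, and let $R_0\ge e^{-\beta q}N$. Suppose that every vertex set $U$ with $|U|\ge R_0$ spans at least $\beta\binom{|U|}2$ edges. Then for $j\ge q$, the graph $\Gamma$ has at most $\binom Nq\binom{R_0}{j-q}$ independent sets of size $j$.

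## 3. Effective divisors force many surfaces of large systole

Let $t>0$ be rational, and let $k>0$ be an integer with $kt\in\mathbb Z$. We regard a section of $k(\kappa-t\delta)$ as a section $F$ of $k\kappa$ that vanishes to order at least $kt$ along the boundary. If $F\neq0$, then $\|F\|$ attains its maximum at a point of $\mathcal M_g$.

**Proposition 3.1.** *There is an absolute constant $C_1$ with the following property. Let $g\ge2$, let $F$ be a nonzero section of $k(\kappa-t\delta)$, and let $X$ be a maximum point of $\|F\|$. Then*
$$\operatorname{sys}(X)\ge2\pi\sqrt t-C_1.$$

*Proof.* Normalize so that $\|F(X)\|=1$. Let $\gamma$ be a shortest closed geodesic of $X$, and let $\ell$ be its length.

Distinct lifts of $\gamma$ to $\mathbb H^2$ are at distance at least $\ell/2$. Otherwise a joining segment, followed by an arc of length at most $\ell/2$ along one lift, would project to an essential loop shorter than $\ell$. So $\gamma$ has an embedded collar of half-width $\ell/4$. Its modulus is
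$$m_0=\frac2\ell\arctan\sinh\frac\ell4 .$$
The function $\pi/m_0-\ell$ tends to $2\pi$ as $\ell\to0$ and to $0$ as $\ell\to\infty$. Hence $\pi/m_0\le\ell+C_1$ for an absolute constant $C_1$.

Fix $m<m_0$, and identify a concentric subcollar with $\{w\in\mathbb C/\mathbb Z:0<\operatorname{Im}w<m\}$. For $z=x+iy$ with $y>0$, replace this subcollar by
$$A_z=\{w\in\mathbb C/\mathbb Z:\ 0<\operatorname{Im}w<y\},$$
attached by the coordinate $w$ at the bottom and by $w-z$ at the top. Call the result $X_z$, so that $X_{im}=X$. This is the plumbing family with parameter $q=e^{2\pi iz}$. It extends over $q=0$ with a stable nodal fibre.

Write $v=\operatorname{Im}w$, and define $\chi$ by $\chi(0)=0$ and $\chi'(v)=\frac2y\sin^2(\pi v/y)$. Then $\chi(y)=1$. For small $\zeta$, the map $w\mapsto w+\zeta\chi(v)$ extends by the identity to a map $X_z\to X_{z+\zeta}$. Hence $\partial/\partial z$ is represented by $\mu=\frac i2\chi'(v)\,d\bar w/dw$, supported on $A_z$.

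By the Schwarz lemma, the hyperbolic metric of $X_z$ is bounded on $A_z$ by the complete hyperbolic metric of $A_z$. Therefore
$$\int_{X_z}|\mu|^2dA\le\int_0^y\frac{\sin^4(\pi v/y)}{y^2}\cdot\frac{\pi^2}{y^2\sin^2(\pi v/y)}\,dv=\frac{\pi^2}{2y^3}.$$
By (2.1), the function
$$\frac1k\log\|F(X_z)\|+\frac{\pi}{2y}+2\pi ty$$
is subharmonic on $0<|q|<1$. It is bounded above near $q=0$, because $F$ vanishes there to order at least $kt$. So it extends subharmonically to the disc. The maximum principle gives
$$\frac\pi{2m}+2\pi tm\le\frac\pi{2y}+2\pi ty\qquad(0<y<m).$$
Thus $t\le1/(4my)$. Letting $y\to m$ and then $m\to m_0$, we obtain $2\pi\sqrt t\le\pi/m_0\le\ell+C_1$. ∎

The area bound $\operatorname{sys}(X)\le2\log(4g-2)$ now gives
$$\tau_g=O(\log^2 g)\qquad(g\ge2). \tag{3.1}$$

**Proposition 3.2.** *Let $g$ be large, and let $t>0$ be rational with $t+1<\tau_g$. Then*
$$\mathcal N_g(2\pi\sqrt t-C_1)\ \ge\ g^{2g}e^{-O(g\log\Lambda)}.$$

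*Proof.* We may assume that $M=\mathcal N_g(2\pi\sqrt t-C_1)$ is finite. Choose surfaces $X_1,\dots,X_M$ as in its definition, and lift them to Teichmüller space. We claim that a section $F$ of $k(\kappa-t\delta)$ that vanishes to order at least $2gk$ at every $X_j$ is zero.

Suppose not, and normalize so that $\max\|F\|=\|F(X)\|=1$. By Proposition 3.1 there is a $2$-quasiconformal map $X_j\to X$ for some $j$. Write its Beltrami coefficient as $\mu/3$, with $\|\mu\|_\infty\le1$. The coefficients $\zeta\mu$, for $|\zeta|<1$, define a holomorphic disc in Teichmüller space. It passes through $X_j$ at $\zeta=0$ and through $X$ at $\zeta=1/3$.

The tangent vector at $\zeta$ is represented by a Beltrami differential of absolute value at most $(1-|\zeta|^2)^{-1}$. Each surface has area less than $4\pi g$. So by (2.1), the Laplacian of $\log\|F\|$ is at least $-8gk(1-|\zeta|^2)^{-2}$. Hence
$$\log\|F\|-2gk\log\big(|\zeta|(1-|\zeta|^2)\big)$$
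is subharmonic on the whole disc. Its value at $1/3$ is $2gk\log(27/8)$. On the circle $|\zeta|=2/3$ it is at most $2gk\log(27/10)$. This contradiction proves the claim.

With $d=3g-3$, the claim gives
$$h^0\big(k(\kappa-t\delta)\big)\le M\binom{2gk+d-1}{d}.$$
On the other hand,
$$\kappa-t\delta=\frac{\kappa}{t+1}+\frac t{t+1}\big(\kappa-(t+1)\delta\big),$$
and the last class is big. So $h^0(k(\kappa-t\delta))\ge h^0(k\kappa/(t+1))$ for sufficiently divisible $k$. Letting $k\to\infty$ gives
$$M\ \ge\ \frac{\kappa^d}{(2g(t+1))^d}=\frac{d!\,V_g}{(4\pi^2g(t+1))^d}.$$
Now apply (F3) and (3.1). ∎

## 4. Few surfaces have systole above $\log g$

This section proves Theorem B(1). Let $g$ be large, and set
$$\rho=\Lambda^{1/12},\qquad p=\rho^{-6},\qquad H=e^{\rho^8},\qquad R=\tfrac14(\Lambda+20\rho^8),\qquad r=R-5\rho .$$
Thus $e^{4R}=gH^{20}$. Throughout the section, $X$ is a closed hyperbolic surface of genus $g$ with
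$$\operatorname{sys}(X)\ge\Lambda+21\Lambda^{2/3}=4R+\rho^8. \tag{4.1}$$

We encode $X$ by a gluing of triangles and then undo about a fraction $p$ of the gluings. We show that (4.1) severely restricts how they can be restored.

### 4.1. Triangulations

**Lemma 4.1.** *The surface $X$ has a geodesic triangulation with $v=O(ge^{-\rho/2})$ vertices, $n=4g-4+2v$ triangles and $E=3n/2$ edges, such that:*

*(a) every triangle has side lengths in $[\rho,2\rho]$ and area in $[3,\pi]$;*

*(b) the dual graph of the lifted triangulation of $\mathbb H^2$ has no cycle of length less than $5\Lambda^2$.*

*Proof.* Choose a maximal $\rho$-separated subset of $X$. The discs of radius $\rho/2$ about its points are embedded and disjoint, which gives the bound on $v$. Take its Delaunay decomposition, and subdivide any non-triangular cells by diagonals. Each triangle has sides of length at least $\rho$, and is inscribed in a circle of some radius $b\le\rho$.

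Let $\alpha$ be the angle between a side of length $l$ and the radius at one of its endpoints. Then
$$\cos\alpha=\frac{\tanh(l/2)}{\tanh b}\ge\tanh(\rho/2).$$
So all angles of the triangles are $O(e^{-\rho/2})$. This proves (a). It also shows that all vertices have degree at least $D=5\Lambda^2$.

The lifted dual graph is therefore a cubic plane graph whose faces have at least $D$ sides. Suppose a cycle of length $l$ encloses $f\ge1$ faces. By Euler's formula, the subgraph on and inside the cycle has $2f-2$ trivalent vertices. It has at most $l$ other vertices, each lying on one enclosed face. Counting corners gives $Df\le3(2f-2)+l$, so $l\ge D$. ∎

Fix such a triangulation for each $X$. Note that $n\le5g$, and that every triangle has diameter at most $2\rho$.

### 4.2. Codes

Consider a triangle with vertices $v_1,v_2,v_3$ in the hyperboloid model and side lengths $l_{ij}$. Parametrize it by the standard simplex, sending $u$ to the radial projection of $\sum u_iv_i$. Its *centre* is the image of $(\frac13,\frac13,\frac13)$.

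Put $G=(\cosh l_{ij})$ and $Q=u^TGu$. The induced metric on the simplex is
$$\frac{(u^TG\,du)^2}{Q^2}-\frac{du^TG\,du}{Q}.$$
Its determinant in the coordinates $u_1,u_2$ is $\det G/Q^3$.

For our triangles $1\le Q\le e^{2\rho}$. Since the area is at least $3$, we also have $\det G\ge1$. Thus the coefficients of the metric and their derivatives in the $l_{ij}$ are bounded by $e^{O(\rho)}$, and its least eigenvalue is at least $e^{-O(\rho)}$.

Round each side length to a nearest multiple of $e^{-C_2\rho}$, where $C_2$ is a large absolute constant. By the estimates above, the rounded lengths define a nondegenerate *model triangle*. Moreover, the identity of the simplex is a $(1+e^{-\rho})$-bi-Lipschitz map from the triangle to its model. These maps agree along common edges, since the parametrization of a side depends only on its length.

Label the triangles $1,\dots,n$, and label the sides of each counterclockwise by $1,2,3$. The resulting *code* consists of the rounded lengths of the $3n$ sides, together with the perfect matching of the sides given by the gluing. Two surfaces with a common code are $2$-quasiconformally homeomorphic. It therefore suffices to count codes up to relabelling.

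A *partial code* is obtained by *cutting* some edges: we forget those pairs of the matching but keep all lengths. A *walk* is a sequence of steps between adjacent triangles across uncut edges. To define its *length*, glue copies of the successive model triangles into a strip, and take the distance in the strip between the first and last centres. The bi-Lipschitz estimate gives two facts.

**(W1)** If a walk of length at most $R$ is lifted to the universal cover of $X$, its first and last centres are at distance at most $R+1$.

**(W2)** A geodesic segment in $X$ of length $r$ that avoids vertices and cut edges determines a walk of length at most $(1+e^{-\rho})(r+4\rho)\le R$.

For a side $a$, let $T(a)$ be its triangle. Let $B(a)$ be the set of triangles reachable from $T(a)$ by a walk with at most $\Lambda^2$ steps and length at most $R$. Call $a$ *rich* if
$$|B(a)|\ge e^R/H .$$
These notions depend only on the partial code.

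### 4.3. Choosing the edges to cut

**Lemma 4.2.** *One can cut a set of edges of $X$ so that at least $j=\lceil pg\rceil$ of the cut edges have both sides rich.*

*Proof.* We use the following elementary *shadow estimate*. Seen from a point of $\mathbb H^2$, a disc of radius $b$ whose centre is at distance $u$ occupies a fraction at most $e^{b-u}$ of all directions.

*Step 1: most geodesics cross few edges.* Give the unit tangent bundle of $X$ the Liouville measure $\nu$, normalized as area times the uniform probability measure on directions. Let $c(\xi,u)$ be the number of edge crossings of the geodesic $\gamma_\xi$ during the time interval $[0,u]$. Invariance of $\nu$ under the geodesic flow gives Crofton's formula
$$\int c(\xi,u)\,d\nu=\frac2\pi\,u\cdot(\text{total edge length})=O(g\rho u).$$

Call $\xi$ *regular* if $\gamma_\xi$ starts in the interior of a triangle, avoids the vertices, and satisfies
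$$c(\xi,u)\le\rho^{3/2}u\qquad\text{for all }u\in[1,\Lambda].$$
Apply Markov's inequality at the dyadic values of $u$. It shows that the irregular vectors have measure $O(g\rho^{-1/2}\log\Lambda)=o(g)$. Call a triangle *good* if the irregular vectors based in it have measure at most $1/2$. All but $o(g)$ triangles are good, so at least $5g$ edges lie between two good triangles.

Let $a$ be a side of a good triangle. Let $U_a$ be the set of regular vectors based in $T(a)$ whose geodesic leaves $T(a)$ through a side other than $a$. A side subtends an angle less than $\pi$ at every interior point, so $\nu(U_a)\ge\frac32-\frac12=1$.

For $\xi\in U_a$, let $W(\xi)$ be the set of edges crossed during $[0,r]$. By convexity and (4.1), the geodesic does not return to $T(a)$ in this time. So $W(\xi)$ does not contain the edge of $a$.

*Step 2: a second moment estimate.* Cut each edge independently with probability $p$. Say that $\xi$ *survives* if no edge of $W(\xi)$ is cut. Put
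$$Z_a=\frac1{\nu(U_a)}\int_{U_a}\mathbf 1_{\{\xi\text{ survives}\}}\,(1-p)^{-|W(\xi)|}\,d\nu(\xi).$$
Then $\mathbb EZ_a=1$. Also, $\mathbb EZ_a^2$ is the average of $(1-p)^{-|W(\xi)\cap W(\xi')|}$ over $U_a\times U_a$.

Fix $\xi$, and lift $\gamma_\xi$ and $\gamma_{\xi'}$ so that they start in the same lift of $T(a)$. If both cross an edge by time $r$, then by (4.1) they cross the same lift of it. Suppose the last crossing of a common edge by $\gamma_\xi$ occurs in $[i,i+1)$, where $i$ is an integer. Then
$$|W(\xi)\cap W(\xi')|\le\rho^{3/2}(i+1),$$
and $\gamma_{\xi'}$ meets the disc of radius $2\rho+1$ about $\gamma_\xi(i)$. The centre of this disc is at distance at least $i-2\rho$ from the base point of $\xi'$. By the shadow estimate, such $\xi'$ form a fraction at most $\pi e^{4\rho+1-i}$ of $U_a$. Hence
$$\mathbb EZ_a^2\le e^{2p\rho^{3/2}(5\rho+1)}+\sum_{i>5\rho}\pi e^{4\rho+1-i}\,e^{2p\rho^{3/2}(i+1)}=1+o(1).$$
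By Chebyshev's inequality, $Z_a\ge\frac12$ with probability $1-o(1)$, uniformly in $a$.

*Step 3: if $Z_a\ge\frac12$, then $a$ is rich.* In this case the surviving vectors have measure at least
$$\tfrac12(1-p)^{\rho^{3/2}\Lambda}=e^{-O(\rho^{15/2})}.$$
For any triangle $T'$, the vectors $\xi\in U_a$ with $\gamma_\xi(r)\in T'$ have measure at most $\pi e^{2\rho-r}$. This follows from the shadow estimate, since by (4.1) at most one lift of $T'$ can be reached from each base point. So the surviving geodesics end in at least
$$e^{R-O(\rho^{15/2})}\ge e^R/H$$
triangles. These triangles lie in $B(a)$, by (W2) and the inequality $\rho^{3/2}\Lambda\le\Lambda^2$.

*Step 4: conclusion.* Consider an edge with sides $a,b$ that lies between good triangles. Whether it is cut is independent of $(Z_a,Z_b)$. So with probability at least $(1-o(1))p$ it is cut and both its sides are rich. The expected number of such edges is at least $(5-o(1))pg\ge j$. Some outcome therefore has at least $j$ of them. ∎

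### 4.4. The conflict graph

Fix a partial code arising from some surface that satisfies (4.1). For sides $a,a'$ put
$$K(a,a')=|B(a)\cap B(a')|.$$
Define a graph $\Gamma$ whose vertices are the ordered pairs $(a,b)$ of rich sides. Join distinct pairs $(a,b)$ and $(a',b')$ if $K(a,a')K(b,b')>0$. This graph depends only on the partial code.

**Lemma 4.3.** *Let $X$ be any surface satisfying (4.1) that gives this partial code. Take the cut edges of $X$ with both sides rich, and order the two sides of each. The resulting pairs form an independent set in $\Gamma$.*

*Proof.* Suppose two distinct cut edges $e=(a,b)$ and $e'=(a',b')$ are adjacent in $\Gamma$. Then two walks lead from $T(a)$ and $T(a')$ to a common triangle, and two walks lead from $T(b)$ and $T(b')$ to a common triangle. Together with $e$ and $e'$, these four walks form a closed path in the dual graph. It has at most $4\Lambda^2+2$ steps and crosses $e$ exactly once.

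Lift this path to $\mathbb H^2$. By (W1), its first and last centres are at distance at most $4(R+1)+8\rho<\operatorname{sys}(X)$. So the lift is closed. It crosses a lift of $e$ exactly once, so it contains a cycle. That cycle has length at most $4\Lambda^2+2$, contradicting Lemma 4.1(b). ∎

**Lemma 4.4.** *For every side $a$ and every $A\ge1$,*
$$\sum_{a':\,K(a,a')\ge A}K(a,a')\le \frac{e^{2R+O(\rho)}}{A}.$$

*Proof.* Choose a surface $X$ satisfying (4.1) that gives the partial code. Fix a lift $x\in\mathbb H^2$ of the centre of $T(a)$. If $K(a,a')>0$, then by (W1) the centre of $T(a')$ has a lift $x'$ at distance $u\le2R+2$ from $x$. This lift is unique by (4.1). Hence every triangle in $B(a)\cap B(a')$ has a lift contained in both discs of radius $R+3\rho$ about $x$ and $x'$.

Let $o$ be the midpoint of $xx'$. For every $y\in\mathbb H^2$,
$$\cosh \operatorname{dist}(y,x)+\cosh \operatorname{dist}(y,x')=2\cosh(u/2)\cosh \operatorname{dist}(y,o).$$
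So the intersection of the two discs lies in a disc about $o$ of area at most $2\pi\cosh(R+3\rho)/\cosh(u/2)$. Since triangles have area at least $3$,
$$K(a,a')\le e^{R-u/2+O(\rho)}.$$

Again by area, at most $e^{i+O(\rho)}$ sides $a'$ have $u\in[i,i+1)$. Their total contribution to the sum is at most $e^{R+i/2+O(\rho)}$. The condition $K(a,a')\ge A$ forces $e^{i/2}\le e^{R+O(\rho)}/A$. Summing the geometric series proves the lemma. ∎

**Lemma 4.5.** *The graph $\Gamma$ has at most $e^{2g}(g/H)^j$ independent sets of size $j=\lceil pg\rceil$.*

*Proof.* Let $U$ be a set of at least $R_0=g^2/H$ vertices, and put
$$S=\sum_{(a,b),(a',b')\in U}K(a,a')K(b,b').$$
Each summand is the size of the intersection of $B(a)\times B(b)$ and $B(a')\times B(b')$. These product sets have size at least $e^{2R}/H^2$, and they lie in a set of size $n^2$. By Cauchy–Schwarz,
$$S\ge\frac{|U|^2e^{4R}}{H^4n^2}\ge\frac{|U|^2H^{16}}{25g}.$$

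Apply Lemma 4.4 with $A=H^6$ and with $A=1$. It shows that the terms with $\max\{K(a,a'),K(b,b')\}\ge H^6$ contribute at most
$$|U|\,e^{4R+O(\rho)}H^{-6}\le\frac{|U|^2H^{15}e^{O(\rho)}}{g}\le\frac S2 .$$
These terms include the diagonal ones, because $e^R/H\ge H^6$. Each remaining term is at most $H^{12}$. So $U$ contains at least $|U|^2H^4/(50g)$ ordered pairs of adjacent vertices. In particular it spans at least $\beta\binom{|U|}2$ edges, where $\beta=H/g$.

The graph has at most $225g^2$ vertices. So (F6) applies with $q=\lceil3g\Lambda/H\rceil\le j$. Since $q\Lambda=o(g)$ and $g^i/i!\le e^g$ for all $i$, the number of independent sets of size $j$ is at most
$$(225g^2)^q\,\frac{(g^2/H)^{j-q}}{(j-q)!}\le e^{2g}(g/H)^j .\qquad∎$$

### 4.5. Proof of Theorem B(1)

Fix $v$, and hence $n$ and $E$. By Lemmas 4.2 and 4.3, every code of a surface satisfying (4.1) is determined by the following successive choices.

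1. The rounded side lengths: at most $e^{O(\rho g)}$ choices.
2. The set of sides belonging to cut edges, of size $2m$ say: at most $2^{3n}$ choices.
3. The matching of the other sides: at most $(3n)^{E-m}$ choices. This determines the partial code. We keep only partial codes that arise from surfaces satisfying (4.1).
4. A set of $j$ cut edges, given as an independent set of $\Gamma$: at most $e^{2g}(g/H)^j$ choices, by Lemma 4.5.
5. The matching of the remaining sides: at most $(3n)^{m-j}$ choices.

So there are at most $e^{O(\rho g)}g^EH^{-j}$ codes.

The relabelling group has order $3^nn!$. Since the surface is connected, the stabilizer of a code acts freely on its $3n$ sides. So every orbit has at least $(n-1)!\ge g^ne^{-O(g)}$ elements.

Now $E-n=2g-2+v$, $g^v=e^{o(g)}$ and $H^{j}\ge e^{\rho^2g}$. Summing over the at most $g$ values of $v$ gives
$$\mathcal N_g(\Lambda+21\Lambda^{2/3})\le g^{2g}e^{O(\rho g)-\rho^2g}\le g^{2g}e^{-\frac12g\Lambda^{1/6}}.\qquad∎$$

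## 5. Constructing effective divisors

Let $\varphi:\overline{\mathcal M}_{g,n}\to\overline{\mathcal M}_g$ be the forgetful map, with $g\ge2$. Let $\omega_i$ be the pullback of $\psi$ from $\overline{\mathcal M}_{g,1}$ under the map that remembers the $i$-th point. These classes are nef. So the operator
$$P(D)=(2g-2)^{-n}\varphi_*(D\cdot\omega_1\cdots\omega_n)$$
takes pseudo-effective divisor classes to pseudo-effective divisor classes.

Computing on the $n$-fold fibre product of the universal curve gives
$$P(\varphi^*D)=D,\qquad P(\omega_i)=\frac{\kappa}{2g-2},\qquad P(\delta_{0,S})=\begin{cases}\kappa/(2g-2)^2,&|S|=2,\\0,&|S|\ge3.\end{cases}$$
Here $\delta_{0,S}$ is the divisor of rational tails marked by $S$. We also have
$$\psi_i=\omega_i+\sum_{S\ni i}\delta_{0,S},\qquad \kappa=\varphi^*\kappa+\psi-\sum_S\delta_{0,S},\qquad\delta_{\rm irr}=\varphi^*\delta_0. \tag{5.1}$$
Hence
$$P(\psi_i)=\frac{2g-3+n}{(2g-2)^2}\,\kappa. \tag{5.2}$$

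### 5.1. Nonseparating nodes

The method of this subsection is that of [BG, §2.5], with different parameters. Let $\sigma$ be the largest integer such that
$$2\pi\sqrt\sigma\le\Lambda-7\log\Lambda .$$

**Proposition 5.1.** *For large $g$, the class $\kappa-(\sigma-1)\delta_0$ is big on $\overline{\mathcal M}_g$.*

*Proof.* Put $J=\lfloor g/\Lambda^4\rfloor$ and $Y_i=\overline{\mathcal M}_{g+J-i,\,2i}$ for $0\le i\le J$. Write $\Psi_i=\psi_{2i-1}+\psi_{2i}$. Gluing the last two points gives a map $\xi_i:Y_i\to Y_{i-1}$ with image $\Delta_{\rm irr}$, and
$$\xi_i^*\delta_{\rm irr}=\delta_{\rm irr}-\Psi_i+(\text{an effective sum of separating boundary divisors}).$$

Let $L$ be a line bundle on $Y_{i-1}$, and let $m'\ge0$. Filtering sections by their order of vanishing along $\Delta_{\rm irr}$ gives
$$h^0(Y_{i-1},L-m'\delta_{\rm irr})\le\sum_{m\ge m'}h^0(Y_i,\ \xi_i^*L+m\Psi_i-m\delta_{\rm irr}).$$
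Iterating this inequality, we get
$$h^0(Y_0,k\kappa)\le\sum_{0\le m_1\le\dots\le m_J}h^0\Big(Y_J,\ k\kappa+\sum_im_i\Psi_i-m_J\delta_{\rm irr}\Big). \tag{5.3}$$
We claim that for some $k>0$, a term with $m_J>\sigma k$ is nonzero. Suppose not.

There is an integer $k_0>0$ such that $k_0\kappa+\sum n_i\psi_i$ has a nonzero section on $Y_J$ for all integers $n_i\ge0$. Indeed, a positive multiple of each $\psi_i$ has a nonzero section, so only finitely many tuples $(n_i)$ need be considered. For these, any sufficiently large and divisible $k_0$ works, because $\kappa$ is ample and the generic stabilizer is trivial.

Each term of (5.3) with $m_J\le\sigma k$ is therefore at most $h^0(Y_J,(k+k_0)(\kappa+\sigma\psi))$. There are $\binom{\sigma k+J}{J}$ such terms, and $\dim Y_0=\dim Y_J+J$. Let $k\to\infty$ through sufficiently divisible values. Asymptotic Riemann–Roch and (F3) give
$$V_{g+J}\le\frac{(2\pi^2\sigma)^J}{J!}\,V_{g,2J}(2\pi\sqrt\sigma,\dots,2\pi\sqrt\sigma)\le 2\left(\frac{2\pi^2e\,\sigma\, e^{2\pi\sqrt\sigma}}{J}\right)^{J}V_{g+J}.$$
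The expression in parentheses is $O(1/\Lambda)$. This contradiction proves the claim.

Apply $P$ to the effective class given by the claim. Here $n=2J$, so (5.2) shows that $P(\psi_i)$ is a multiple of $\kappa$ with coefficient at most $1/g$. Using (5.1) and dividing by $m_J$, we find that
$$\Big(\frac k{m_J}+\frac{2J}{g}\Big(1+\frac k{m_J}\Big)\Big)\kappa-\delta_0$$
is pseudo-effective. The coefficient of $\kappa$ is at most $1/\sigma+4\Lambda^{-4}$, which is less than $1/(\sigma-1)$. Since $\kappa$ is ample, the proposition follows. ∎

### 5.2. Separating nodes

Substituting $\lambda=(\kappa+\delta)/12$ shows that Moriwaki's class (F5) is a positive multiple of
$$\kappa-\frac{g-1}{2g+1}\delta_0-\sum_{i=1}^{\lfloor g/2\rfloor}\Big(\frac{12i(g-i)}{2g+1}-1\Big)\delta_i .$$
The coefficient in parentheses is at least $2i-1\ge i$. Therefore
$$\kappa-\sum_{i=1}^{\lfloor g/2\rfloor}i\,\delta_i\quad\text{is pseudo-effective.} \tag{5.4}$$
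The growth in $i$ comes from Moriwaki's elementary transformations. The unmodified kernel bundle gives only bounded coefficients, which would not suffice below.

**Proposition 5.2.** *Let $g$ be large, and let $t$ be rational with $\Lambda\le t\le\Lambda^2$. If $\kappa-t\delta_0$ is $\mathbb Q$-effective, then $\tau_g\ge t-1$.*

*Proof.* Remove the boundary components from an effective representative. This gives an effective $\mathbb Q$-divisor $D$, containing no boundary divisor, of class
$$\kappa-\sum_{i\ge0}t_i\delta_i,\qquad t_0\ge t,\quad t_i\ge0.$$
We first show by induction that $t_i\ge t$ for $1\le i\le\Lambda^4$. Note that $i<g/2$ in this range.

Map $\overline{\mathcal M}_{i,1}$ to $\overline{\mathcal M}_g$ by attaching a fixed general pointed curve of genus $g-i$. The image is not contained in $D$. Under this map:

- $\delta_i$ pulls back to $-\psi$;
- $\delta_0,\dots,\delta_{i-1}$ pull back to the boundary classes of $\overline{\mathcal M}_{i,1}$;
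- the other boundary classes pull back to zero.

By the inductive hypothesis and $t_0\ge t$, the class $\kappa+t_i\psi-t\delta$ is therefore $\mathbb Q$-effective on $\overline{\mathcal M}_{i,1}$.

If $i=1$, then $\kappa=\psi=\delta/12$. So $t_1\ge12t-1\ge t$.

If $i\ge2$, apply $P$. We find that
$$\Big(1+\frac{1+t_i}{2i-2}\Big)\kappa-t\delta$$
is pseudo-effective on $\overline{\mathcal M}_i$. Hence
$$1+t_i\ge\frac{2i-2}{\tau_i}\,(t-\tau_i).$$
By (F4), $(2i-2)/\tau_i\ge10$. By (3.1), $\tau_i=O(\log^2\Lambda)\le t/2$. Thus $t_i\ge5t-1\ge t$, which completes the induction.

Now add $t/\Lambda^4$ times the class (5.4) to $D$. For $i>\Lambda^4$, this raises the coefficient of $-\delta_i$ to at least $t$. So $(1+t/\Lambda^4)\kappa-t\delta$ is pseudo-effective, and
$$\tau_g\ge\frac{t}{1+t/\Lambda^4}\ge t-\frac{t^2}{\Lambda^4}\ge t-1.\qquad∎$$

## 6. Proofs of the main results

**Theorem A.** Propositions 5.1 and 5.2 give $\tau_g\ge\sigma-2$. Hence
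$$2\pi\sqrt{\tau_g}\ge\Lambda-7\log\Lambda-o(1),$$
which proves the first inequality.

For the second, let $t$ be rational with $0<t<\tau_g-1$. Suppose that $2\pi\sqrt t-C_1\ge\Lambda+21\Lambda^{2/3}$. The function $\mathcal N_g$ is non-increasing, so Proposition 3.2 and Theorem B(1) give
$$g^{2g}e^{-O(g\log\Lambda)}\le g^{2g}e^{-\frac12g\Lambda^{1/6}}.$$
This is false for large $g$. Letting $t\to\tau_g-1$, we get
$$2\pi\sqrt{\tau_g-1}\le\Lambda+21\Lambda^{2/3}+C_1,$$
which implies the second inequality. The formula for $s_g$ follows from $s_g=12/(1+\tau_g)$. ∎

**Theorem B.** Part (1) was proved in §4. For part (2), apply Proposition 3.2 with $t=\sigma-4$. For this value, $t+1<\tau_g$ and $2\pi\sqrt t-C_1\ge\Lambda-8\log\Lambda$. ∎

**Corollary.** Choose a rational $s$ with $s_g<s<(48\pi^2+\varepsilon)/\Lambda^2$. Let $Z$ be the support of an effective $\mathbb Q$-divisor of class $s\lambda-\delta$. Since $\lambda$ is nef, the first assertion follows.

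Conversely, suppose that a class has nonnegative degree on all curves not contained in some proper closed subset. Then it is pseudo-effective, by [BDPP] applied to a resolution of the coarse moduli space. By Theorem A, the class $(48\pi^2-\varepsilon)\Lambda^{-2}\lambda-\delta$ is not pseudo-effective for large $g$. ∎
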